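\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Sharp Payne-P\'olya-Weinberger inequalities]{Sharp Payne-P\'olya-Weinberger inequalities on Cartan-Hadamard manifolds and minimal submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 58J50; Secondary 35P15, 53C21, 53C42}
\keywords{Payne-P\'olya-Weinberger inequality; Cartan-Hadamard manifold; minimal submanifold; sharp constant; rigidity}

\begin{abstract}
The ratio of the first two Dirichlet eigenvalues of a domain in $\mathbb R^n$ is largest for balls. We extend this inequality to curved spaces by an argument which uses no symmetrization.

$\bullet$ It holds with its Euclidean constant on every {\it Cartan-Hadamard manifold}, and on every {\it minimal submanifold} of one, in any codimension. Only flat, totally geodesic balls are extremal. A negative upper curvature bound gives a sharp comparison with hyperbolic balls.

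$\bullet$ On the {\it sphere}, the theorem of Ashbaugh and Benguria holds for all domains of at most half the total volume, whether or not they lie in a hemisphere.

Arbitrary submanifolds and non-compact rank-one symmetric spaces are also treated.
\end{abstract}

\maketitle

\section{Introduction and main results}

A classical problem of spectral geometry is to bound the second Dirichlet eigenvalue of a domain by the first one. Payne, P\'olya and Weinberger \cite{PPW} conjectured in 1956 that the disc maximizes their ratio among plane domains. Ashbaugh and Benguria \cite{AB92} proved this in all dimensions: every bounded domain $\Omega\subset\mathbb R^n$ satisfies
\begin{equation}\label{PPW}
\frac{\lambda_2(\Omega)}{\lambda_1(\Omega)}\leq {\sf K}_n:=\frac{j_{n/2,1}^2}{j_{n/2-1,1}^2},
\end{equation}
where $j_{\alpha,1}$ is the first positive zero of the Bessel function of order $\alpha$. Equivalently, $\lambda_2(\Omega)\le\lambda_2(B)$ for the ball $B$ with $\lambda_1(B)=\lambda_1(\Omega)$. In this form the result was extended by Ashbaugh and Benguria \cite{AB01} to domains contained in a hemisphere, and by Benguria and Linde \cite{BL} to hyperbolic space. All three proofs rely on rearrangements and on a comparison theorem of Chiti \cite{Chiti}.

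For variable curvature, the closest result we know is due to Edelen \cite{Edelen}. He bounds $\lambda_2-\lambda_1$ under an upper sectional curvature bound, a lower Ricci bound and an isoperimetric inequality. His estimate contains a factor which depends on the diameter and exceeds $1$ unless the two curvature bounds agree. The isoperimetric hypothesis is now available through the recent proofs of the Cartan-Hadamard conjecture; see Chen, Ghomi and Wang \cite{CGW} for dimension five, and the preprints \cite{OpenAI,ADNR} for all dimensions. This does not remove the factor, which reflects the excess volume of geodesic balls. On minimal submanifolds of Euclidean space there are universal but non-sharp bounds, such as $\lambda_2/\lambda_1\le 1+4/n$; see Cheng \cite{Cheng}, Chen and Cheng \cite{CC}, and El Soufi, Harrell and Ilias \cite{EHI}. To our knowledge, the validity of \eqref{PPW} has remained open both on Cartan-Hadamard manifolds and on minimal submanifolds, even for minimal surfaces in $\mathbb R^3$.

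We settle both questions here. Our starting point is Krist\'aly's work \cite{Kristaly} on sharp Morrey-Sobolev inequalities. In it, the radial Euclidean extremals are composed with the distance from a point, their energy is estimated by comparison geometry, and equality in the comparison yields rigidity. That argument is used in \cite{Kristaly} for non-negative Ricci curvature, while non-positive curvature is handled by symmetrization. We show that for \eqref{PPW} transplantation alone succeeds in non-positive curvature, provided that the first {\it two} model eigenfunctions are transplanted together.

Some terminology is needed. A {\it Cartan-Hadamard manifold} is a complete, simply connected Riemannian manifold with non-positive sectional curvature. A {\it submanifold} of $M$ is a smooth manifold $\Sigma$ of dimension $n\ge2$, without boundary and possibly incomplete, isometrically immersed in $M$. The trace of its second fundamental form is denoted by $H$, and $\Sigma$ is {\it minimal} if $H=0$. {\it The case $\Sigma=M$ is included.} A {\it domain} is a non-empty, connected, relatively compact open set $\Omega\subset\Sigma$; no boundary regularity is assumed.

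Let $B_\kappa(R)$ be a ball of radius $R$ in the simply connected $n$-dimensional space form of curvature $\kappa$. We call $\Omega$ a {\it $\kappa$-ball} if it is obtained by removing a set of zero capacity from an open set $U\subset\Sigma$ which is embedded and totally geodesic in $M$ and isometric to some $B_\kappa(R)$.\\

\noindent (I) {\bf Sharp inequalities on minimal submanifolds.} The main result of the paper is the following.

\begin{theorem}\label{thm-CH}
Let $M$ be a Cartan-Hadamard manifold with sectional curvature at most $\kappa\le0$, and let $\Sigma$ be an $n$-dimensional minimal submanifold of $M$.
\begin{itemize}
\item[{\rm (i)}] {\rm [Sharpness]} For every domain $\Omega\subset\Sigma$ there is a unique $R>0$ with $\lambda_1(B_\kappa(R))=\lambda_1(\Omega)$, and
\begin{equation}\label{main}
\lambda_2(\Omega)\le\lambda_2(B_\kappa(R)).
\end{equation}
Moreover,
$$\sup_{\Omega\subset\Sigma}\frac{\lambda_2(\Omega)}{\lambda_1(\Omega)}={\sf K}_n.$$
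\item[{\rm (ii)}] {\rm [Extremals]} Equality holds in \eqref{main} if and only if $\Omega$ is a $\kappa$-ball. In particular, the ratio equals ${\sf K}_n$ exactly for $0$-balls.
\end{itemize}
\end{theorem}

\begin{remark}\rm
For $\Sigma=M$, the theorem gives \eqref{PPW} on every Cartan-Hadamard manifold, with no lower curvature bound. All geodesic balls about a given point are extremal if and only if $M$ is isometric to $\mathbb R^n$. The proof uses no isoperimetric inequality. It also does not use the results of \cite{AB92,BL}, which it recovers.
\end{remark}

In positive curvature the same method removes the hemisphere assumption of \cite{AB01}.

\begin{theorem}\label{thm-sphere}
Let $\Sigma$ be an $n$-dimensional minimal submanifold of the unit sphere $\mathbb S^N$, $N\ge n$.
\begin{itemize}
\item[{\rm (i)}] Let $\Omega\subset\Sigma$ be a domain with $\lambda_1(\Omega)\ge n$, and define $R\le\pi/2$ by $\lambda_1(B_1(R))=\lambda_1(\Omega)$. Then $\lambda_2(\Omega)\le\lambda_2(B_1(R))$, with equality if and only if $\Omega$ is a $1$-ball.
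\item[{\rm (ii)}] Let $\Omega\subset\mathbb S^n$ be a domain with ${\rm Vol}(\Omega)\le\frac12{\rm Vol}(\mathbb S^n)$, and let $\Omega^\star$ be a cap of the same volume. Then
$$\frac{\lambda_2(\Omega)}{\lambda_1(\Omega)}\le\frac{\lambda_2(\Omega^\star)}{\lambda_1(\Omega^\star)},$$
with equality if and only if $\Omega$ is a cap up to a set of zero capacity.
\end{itemize}
\end{theorem}

\vspace{0.3cm}

\noindent (II) {\bf Sharp inequalities on general submanifolds and symmetric spaces.} For arbitrary submanifolds of Euclidean space, the results of \cite{CC,EHI} give
$$\lambda_2(\Omega)+\tfrac14H_0^2\le\left(1+\tfrac4n\right)\left(\lambda_1(\Omega)+\tfrac14H_0^2\right),\qquad H_0=\sup_\Omega|H|.$$
At the price of changing the coefficient of $H_0^2$, we obtain the best leading constant.

\begin{theorem}\label{thm-H}
There is ${\sf c}_n>0$, depending only on $n$, such that every domain $\Omega$ in an $n$-dimensional submanifold $\Sigma$ of a Cartan-Hadamard manifold satisfies
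$$\lambda_2(\Omega)+{\sf c}_nH_0^2\le{\sf K}_n\left(\lambda_1(\Omega)+{\sf c}_nH_0^2\right).$$
On no $\Sigma$ can ${\sf K}_n$ be replaced by a smaller number.
\end{theorem}

By Nash's embedding theorem, every closed Riemannian $n$-manifold therefore admits a constant $C$ such that $\lambda_2(\Omega)\le{\sf K}_n\lambda_1(\Omega)+C$ for all its domains.

The last statement is the Dirichlet counterpart of a theorem of Aithal and Santhanam \cite{AS} on Neumann eigenvalues. We record it because the proof requires no isoperimetric property of geodesic balls.

\begin{theorem}\label{thm-ross}
Let $\Omega$ be a domain in a complex, quaternionic or octonionic hyperbolic space, and let $B$ be a geodesic ball of the same space with $\lambda_1(B)=\lambda_1(\Omega)$. Then $\lambda_2(\Omega)\le\lambda_2(B)$, with equality if and only if $\Omega$ is a geodesic ball up to a set of zero capacity.
\end{theorem}

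Our test functions are those of Ashbaugh and Benguria \cite{AB92,AB01}, and the choice of their center goes back to Weinberger \cite{Weinberger}. Transplantation to minimal submanifolds was used by Cheng, Li and Yau \cite{CLY}, and by Bessa and Montenegro \cite{BM}. Completing a square with a solution of a Riccati equation is also classical; see \cite{KKPZ} for its use on manifolds. The new ingredient is Proposition \ref{prop-key}, a quadratic inequality valid for every function and every center. It replaces the rearrangements, Chiti's theorem and the fine monotonicity lemmas of \cite{AB92,AB01,BL}.

{\it Organization of the paper.} Section \ref{sect-2} collects the comparison estimates and describes the model eigenfunctions. The quadratic inequality and Theorems \ref{thm-CH} and \ref{thm-sphere} are proved in Section \ref{sect-3}. Theorems \ref{thm-H} and \ref{thm-ross} are deduced in Section \ref{sect-4}.

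\section{Preliminaries}\label{sect-2}

The symbols $\nabla$, $\Delta$ and ${\rm div}$ refer to $\Sigma$, and integrals over subsets of $\Sigma$ are taken with respect to its Riemannian measure. The eigenvalues $\lambda_k(\Omega)$ are given by the min-max principle on $H_0^1(\Omega)$, whose elements are extended by zero to $\Sigma$. A first eigenfunction $u$ can be chosen smooth and positive in $\Omega$, and
\begin{equation}\label{minmax}
\lambda_2(\Omega)\int_\Omega f^2\le\int_\Omega|\nabla f|^2\qquad\text{if } f\in H^1_0(\Omega),\ \int_\Omega fu=0.
\end{equation}

Let $s=s(r)$ solve $s''+\kappa s=0$ with $s(0)=0$ and $s'(0)=1$, and put $c=s'$. Thus $c^2+\kappa s^2=1$. Given $o\in M$, write $r=d(o,\cdot)$ and $\theta=r^{-1}\exp_o^{-1}$, so that $\theta$ takes values in the unit sphere of $T_oM$. We use the Hessian and Rauch comparison theorems in the following form; see \cite{Petersen}.

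\begin{theorem}\label{comparison}{\rm [Comparison]}
Let $M$ be a Cartan-Hadamard manifold with sectional curvature at most $\kappa\le0$. Every vector $v$ tangent to $M\setminus\{o\}$ satisfies
$${\rm Hess}_M\, r(v,v)\ge\frac{c(r)}{s(r)}\left(|v|^2-{\rm d}r(v)^2\right),\qquad |{\rm d}\theta(v)|^2\le\frac{|v|^2-{\rm d}r(v)^2}{s(r)^2}.$$
On $\mathbb S^N\setminus\{\pm o\}$ both relations are equalities, with $\kappa=1$.
\end{theorem}

Restrict $r$ and $\theta$ to $\Sigma$, and set $\tau=|\nabla r|^2\in[0,1]$. The set $\{r=0\}$ is discrete in $\Sigma$. Away from it, $\Delta r$ is the trace of ${\rm Hess}_M\,r$ over $T\Sigma$ plus $\langle H,\nabla^Mr\rangle$. Taking traces in Theorem \ref{comparison}, we get
\begin{equation}\label{traced}
E:=\Delta r-(n-\tau)\frac cs\ge-|H|\sqrt{1-\tau},\qquad |\nabla\theta|^2\le\frac{n-\tau}{s^2}.
\end{equation}

Next we describe the model ball $B_\kappa(R)$. Throughout, either $\kappa\le0$ and $R>0$, or $\kappa=1$ and $0<R\le\pi/2$. In both cases $c>0$ on $(0,R)$. Put
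$$J=s^{n-1},\qquad a=-\left(\frac{J'}{J}\right)'=\frac{n-1}{s^2},$$
and
$$\lambda=\lambda_1(B_\kappa(R)),\qquad \Lambda=\lambda_2(B_\kappa(R)),\qquad\gamma=\Lambda-\lambda>0.$$
The number $\lambda$ is continuous and strictly decreasing in $R$. Its range is $(-(n-1)^2\kappa/4,\infty)$ if $\kappa\le0$, and $[n,\infty)$ if $\kappa=1$; see Chavel \cite[Chapter II]{Chavel}. In particular, $\lambda\ge n\kappa$. For $\kappa=0$ one has $\Lambda={\sf K}_n\lambda$.

The eigenfunctions for $\lambda$ and $\Lambda$ are $z(r)$ and the components of $w(r)\theta$, where
\begin{equation}\label{odes}
z''+\frac{J'}Jz'+\lambda z=0,\qquad w''+\frac{J'}Jw'+(\Lambda-a)w=0.
\end{equation}
Both $z$ and $w$ are analytic near $[0,R]$, positive on $(0,R)$, and have a simple zero at $R$. The function $z$ is even with $z(0)>0$, and $w$ is odd with $w'(0)>0$.

For later use, we recall why the lowest eigenvalue of the second equation in \eqref{odes} is $\lambda_2$ of the ball. The first non-zero eigenvalue of the geodesic sphere of radius $r$ is $a(r)$, and the components of $\theta$ are eigenfunctions for it. Hence the components of $w\theta$ minimize the Rayleigh quotient among functions with zero mean on all these spheres. The derivative of the second radial eigenfunction solves the second equation in \eqref{odes} with its own eigenvalue in place of $\Lambda$, and vanishes at $0$ and somewhere in $(0,R)$. By Sturm comparison, that eigenvalue is larger than the one of $w$.

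\section{Sharp inequalities on minimal submanifolds}\label{sect-3}

We begin by localizing at a point, as in \cite[Proposition 3.1]{Kristaly}.

\begin{proposition}\label{prop-local}
Let $A,C\in\mathbb R$. If $\lambda_2(\Omega)\le A\lambda_1(\Omega)+C$ for all sufficiently small geodesic balls $\Omega$ about a point of $\Sigma$, then $A\ge{\sf K}_n$.
\end{proposition}

{\it Proof.} Let $\Omega_\rho$ be the ball of radius $\rho$. In normal coordinates, its metric rescaled by $\rho^{-2}$ converges uniformly to that of $B_0(1)$ as $\rho\to0$. The min-max principle gives $\rho^2\lambda_k(\Omega_\rho)\to\lambda_k(B_0(1))$. Multiply the assumed inequality by $\rho^2$ and let $\rho\to0$. \hfill $\square$\\

The quotient $\varphi=w/z$ is odd and analytic near $[0,R]$, and positive on $(0,R]$. We normalize it by $\varphi(R)=1$. On $(0,R)$ we define
$$p=-\frac{z'}z,\qquad\psi=1-\varphi^2,\qquad y=\psi p+\varphi\varphi'.$$
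Note that $p>0$, because $(Jz')'=-\lambda Jz<0$. By \eqref{odes},
\begin{equation}\label{riccati}
p'=\lambda+p^2-\frac{J'}Jp,\qquad\varphi''+\left(\frac{J'}J-2p\right)\varphi'=(a-\gamma)\varphi.
\end{equation}
Differentiating $y$ and using \eqref{riccati}, we find
\begin{equation}\label{identity}
y'+\frac{J'}Jy-\psi p^2-\lambda\psi+\gamma\varphi^2=(\varphi')^2+a\varphi^2.
\end{equation}
In positive codimension we shall also need the function
\begin{equation}\label{D-def}
D=\frac{nc}{s}\,y-\lambda\psi+\left(\gamma-\frac n{s^2}\right)\varphi^2.
\end{equation}

\begin{proposition}\label{prop-ode}
The model functions have the following properties.
\begin{itemize}
\item[{\rm (i)}] $\varphi'>0$ on $(0,R)$, $\varphi'(R)=0$ and $3\varphi''(R)=a(R)-\gamma<0$. Consequently, $\psi,y>0$ on $(0,R)$, the functions $y$ and $\psi p^2$ are analytic near $[0,R]$, $y$ is odd, and $y(R)=0$.
\item[{\rm (ii)}] $D>0$ on $(0,R)$, and $\gamma>n/s(R)^2$.
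\end{itemize}
\end{proposition}

{\it Proof.} (i) The function $F=Jz^2\varphi'$ vanishes at $0$ and at $R$, and
$$F'=(a-\gamma)Jz^2\varphi.$$
Since $a$ is strictly decreasing on $(0,R]$, the function $F'$ must change sign exactly once in $(0,R)$, from positive to negative. Hence $F>0$ on $(0,R)$ and $a(R)<\gamma$. As $r\to R$,
$$F(r)\sim\tfrac13(a(R)-\gamma)J(R)z'(R)^2(r-R)^3.$$
Division by $Jz^2$ gives the values of $\varphi'(R)$ and $\varphi''(R)$. Thus $\psi$ has a double zero at $R$, where $p$ has a simple pole, and the other assertions follow.

(ii) Put
$$b=\frac\gamma n,\qquad h=\frac{\varphi'}\varphi,\qquad p_0=\frac{\lambda s}{nc},\qquad h_0=\frac{1-bs^2}{sc}.$$
Then
\begin{equation}\label{D-split}
D=\frac{nc}s\left[\psi(p-p_0)+\varphi^2(h-h_0)\right].
\end{equation}
We show that $p\ge p_0$ and $h>h_0$; for the first inequality compare \cite{BM}. By \eqref{riccati},
$$(p-p_0)'+\left(\frac{J'}J-p-p_0\right)(p-p_0)=\frac\lambda n\left(\frac\lambda n-\kappa\right)\frac{s^2}{c^2}\ge0.$$
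So $(p-p_0)J\exp(-\int_0^r(p+p_0))$ is non-decreasing. It vanishes at $0$, whence
\begin{equation}\label{p-bound}
p\ge p_0\ge\kappa\frac sc\quad\text{on }(0,R).
\end{equation}

By \eqref{riccati} again, $h'=-h^2-(J'/J-2p)h+a-\gamma$. Moreover,
$$h_0'=-\frac1{s^2}+\frac{\kappa-b}{c^2},\qquad\frac{J'}Jh_0=a-(n-1)b.$$
Therefore $\delta=h-h_0$ satisfies
\begin{align*}
\delta'+\left(h+h_0+\frac{J'}J-2p\right)\delta&=-h_0'-h_0^2-b+2ph_0\\
&=\frac{(b-\kappa)(2-bs^2)}{c^2}+2ph_0.
\end{align*}
The set $I=\{r\in(0,R):bs(r)^2\le1\}$ is an initial subinterval of $(0,R)$, and $h_0\ge0$ on it. By \eqref{p-bound}, the right-hand side is bounded below on $I$ by
$$\frac{(b-\kappa)(2-bs^2)+2\kappa(1-bs^2)}{c^2}=\frac{b(1-bs^2+c^2)}{c^2}\ge b.$$
With $\mu=Jz^2\varphi\exp(\int_{R/2}^rh_0)$, this means that
\begin{equation}\label{mu}
(\mu\delta)'\ge b\mu>0\quad\text{on }I.
\end{equation}
Near $0$, both $h$ and $h_0$ equal $1/r+O(r)$, and $\mu$ is comparable to $r^{n+1}$. Hence $\mu\delta\to0$ as $r\to0$, and $\delta>0$ on $I$. Outside $I$ we have $h_0<0<h$. In view of \eqref{D-split}, $D>0$ on $(0,R)$.

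Finally, suppose that $bs(R)^2\le1$. Then $I=(0,R)$ and $0\le h_0<h$ there. Since $h$ is bounded near $R$ and $z(R)=0$, we get $\mu\delta\to0$ as $r\to R$. This contradicts \eqref{mu}. \hfill $\square$\\

We now transplant these functions. Extend them by $\varphi=1$ and $\psi=y=0$ on $[R,\infty)$. Then $\varphi$ is of class $C^1$ and $y$ is Lipschitz. Let $M$ be as in Theorem \ref{thm-CH}, or let $M=\mathbb S^N$ and $\kappa=1$. Fix $o\in M$.

On the sphere we keep $\theta$, but {\it redefine $r$ as the distance from the pair $\{o,-o\}$}. Identify both $T_o\mathbb S^N$ and $T_{-o}\mathbb S^N$ with $o^\perp$. The map $\theta$ is then the same for the two poles. So \eqref{traced} remains true on $\{0<r<\pi/2\}$, while $|\nabla\theta|^2\le n$ on $\{r=\pi/2\}$.

In both cases,
$$\Phi=\varphi(r)\theta:\Sigma\to T_oM$$
is a $C^1$ map with $|\Phi|=\varphi(r)$. For a domain $\Omega\subset\Sigma$ and $f\in H^1_0(\Omega)$, set
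$$\mathcal Q(f)=\int_\Sigma\left(|\nabla f|^2-\lambda f^2\right)-\int_\Sigma\left(|\nabla(f\Phi)|^2-\Lambda|f\Phi|^2\right).$$

\begin{proposition}\label{prop-key}
For every $n$-dimensional submanifold $\Sigma$ of $M$, every $o\in M$ and every $f\in H^1_0(\Omega)$,
\begin{equation}\label{key}
\begin{split}
\mathcal Q(f)\ge{}&\int_{\{r<R\}}\left(\psi|\nabla f+pf\nabla r|^2+\big[(1-\tau)D+yE\big]f^2\right)\\
&+\left(\gamma-\frac n{s(R)^2}\right)\int_{\{r\ge R\}}f^2.
\end{split}
\end{equation}
If $\Sigma$ is minimal, each term on the right is non-negative, and so $\mathcal Q(f)\ge0$.
\end{proposition}

{\it Proof.} By Proposition \ref{prop-ode} (i), both sides are quadratic forms in $(f,\nabla f)$ with coefficients bounded on $\Omega$. We may thus assume that $f\in C_0^\infty(\Omega)$. Since $|\theta|=1$,
$$|\nabla(f\Phi)|^2=\varphi^2|\nabla f|^2+2\varphi\varphi'f\langle\nabla f,\nabla r\rangle+\left((\varphi')^2\tau+\varphi^2|\nabla\theta|^2\right)f^2.$$
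Also, $\Lambda\varphi^2-\lambda=\gamma\varphi^2-\lambda\psi$. Hence the integrand of $\mathcal Q(f)$ equals $(\gamma-|\nabla\theta|^2)f^2$ on $\{r\ge R\}$. On $\{0<r<R\}$ it equals
\begin{align*}
&\psi|\nabla f+pf\nabla r|^2-\langle\nabla f^2,y\nabla r\rangle\\
&\qquad+\left(\gamma\varphi^2-\lambda\psi-\psi p^2\tau-(\varphi')^2\tau-\varphi^2|\nabla\theta|^2\right)f^2.
\end{align*}
The vector field $y(r)\nabla r$ is locally Lipschitz on $\Sigma$, because $y$ is odd and $y(R)=0$. It vanishes on $\{r\ge R\}$, so its divergence is zero almost everywhere on that set. Integrating by parts, we obtain the identity
\begin{equation}\label{exact}
\mathcal Q(f)=\int_{\{r<R\}}\left(\psi|\nabla f+pf\nabla r|^2+Wf^2\right)+\int_{\{r\ge R\}}\left(\gamma-|\nabla\theta|^2\right)f^2,
\end{equation}
where
$$W=\left(y'-\psi p^2-(\varphi')^2\right)\tau+y\Delta r-\lambda\psi+\gamma\varphi^2-\varphi^2|\nabla\theta|^2.$$
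By \eqref{traced},
$$W-yE\ge\left(y'-\psi p^2-(\varphi')^2\right)\tau+(n-\tau)\left(\frac csy-\frac{\varphi^2}{s^2}\right)-\lambda\psi+\gamma\varphi^2.$$
The right-hand side is affine in $\tau$. It vanishes at $\tau=1$ by \eqref{identity}, and equals $D$ at $\tau=0$ by \eqref{D-def}. It is therefore $(1-\tau)D$. On $\{r\ge R\}$ we have $|\nabla\theta|^2\le n/s(R)^2$, and \eqref{key} follows.

If $H=0$, then $E\ge0$ by \eqref{traced}, and Proposition \ref{prop-ode} gives the remaining signs. \hfill $\square$\\

{\it Proof of Theorem \ref{thm-CH}.} (i) We first check that $R$ exists. Take a point of $M$ outside the image of $\overline\Omega$, let $r$ be the distance from it, and let $r_0=\max_{\overline\Omega}r$. By \eqref{traced}, on $\Omega$ we have
$$\Delta r\ge m:=(n-1)\frac{c(r_0)}{s(r_0)}>(n-1)\sqrt{-\kappa}.$$
Thus $m\int f^2\le\int f^2\Delta r\le2\|f\|_{L^2}\|\nabla f\|_{L^2}$ for $f\in C_0^\infty(\Omega)$, and
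\begin{equation}\label{mckean}
\lambda_1(\Omega)\ge\frac{m^2}4>-\frac{(n-1)^2\kappa}4.
\end{equation}
Hence there is exactly one $R$ for which $\lambda=\lambda_1(\Omega)$.

Let $u>0$ be a first eigenfunction of $\Omega$, and put $G(t)=\int_0^t\varphi$. The function
$$M\ni o\longmapsto\int_\Omega G(d(o,\cdot))u^2$$
is of class $C^1$ and tends to $+\infty$ at infinity. Its gradient at $o$ is $-\int_\Omega\Phi u^2$. We take for $o$ a minimum point, so that
\begin{equation}\label{center}
\int_\Omega\Phi u^2=0.
\end{equation}
The components of $u\Phi$ in an orthonormal basis of $T_oM$ are then admissible in \eqref{minmax}. Summing over them, and using $\int|\nabla u|^2=\lambda\int u^2$, we get
\begin{equation}\label{rayleigh}
\lambda_2(\Omega)\int_\Omega\varphi^2u^2\le\int_\Omega|\nabla(u\Phi)|^2=\Lambda\int_\Omega\varphi^2u^2-\mathcal Q(u).
\end{equation}
Now \eqref{main} follows from Proposition \ref{prop-key}. The choice $\kappa=0$ is always allowed, and it gives $\lambda_2(\Omega)\le{\sf K}_n\lambda_1(\Omega)$. By Proposition \ref{prop-local}, the supremum of the ratio is ${\sf K}_n$.

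(ii) Removing a set of zero capacity does not change $H^1_0$, so $\kappa$-balls give equality. Conversely, assume equality in \eqref{main}. By \eqref{rayleigh}, $\mathcal Q(u)=0$, and every term in \eqref{key} vanishes. Note that $\nabla u+pu\nabla r=z\nabla(u/z)$ and that $u>0$ in $\Omega$. The strict inequalities in Proposition \ref{prop-ode} then yield the following:
\begin{itemize}
\item[(a)] $r<R$ almost everywhere in $\Omega$;
\item[(b)] $\tau=1$ and $E=0$ in $\Omega\cap\{0<r<R\}$;
\item[(c)] $u/z(r)$ is almost everywhere constant on each connected component of $\{r<R\}\subset\Sigma$.
\end{itemize}

We claim that $r<R$ everywhere in $\Omega$. Suppose that $x\in\Omega$ and $r(x)\ge R$. By (a), (b) and continuity, $r(x)=R$ and the gradient of $d(o,\cdot)|_\Sigma$ has length one at $x$. So some arc in $\Omega\cap\{r<R\}$ tends to $x$. Along this arc $u$ is a constant multiple of $z(r)$. Hence $u(x)=0$, which is impossible.

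Thus $\Omega$ lies in one component $U$ of $\{r<R\}$. By (c), $u=Cz(r)$ almost everywhere in $U$, with $C>0$. The quasi-continuous representative of a function in $H_0^1(\Omega)$ vanishes quasi-everywhere outside $\Omega$; see \cite[Section 3.3]{HP}. It follows that $U\setminus\Omega$ has zero capacity. In particular $\overline U=\overline\Omega$ is compact, and (b) holds in $U\cap\{r>0\}$.

It remains to identify $U$. Since $\tau=1$, the field $\nabla^Mr$ is tangent to $U$. The integral curves of $\nabla r$ are therefore radial geodesics of $M$. They exist for all values $r\in(0,R)$, because $U\cap\{r\le\rho\}$ is compact for $\rho<R$. Followed backwards, each of them ends at a point of the finite set $U\cap\{r=0\}$. This endpoint is a locally constant function of the starting point. As $U$ is connected, $U\cap\{r=0\}$ consists of a single point $x_0$.

Consequently, $r$ is the intrinsic distance from $x_0$ in $U$, and the integral curves give polar coordinates on $U$. The immersion maps $U$ diffeomorphically onto the image under $\exp_o$ of the ball of radius $R$ in $T_{x_0}\Sigma\subset T_oM$.

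The function $E$ is the trace over $T\Sigma$ of the non-negative form ${\rm Hess}_M\,r-\frac cs(\langle\cdot,\cdot\rangle-{\rm d}r^2)$. Since $E=0$, this form vanishes on $TU$. Since $\nabla^Mr$ is tangent to $U$, the intrinsic Hessian of $r$ is the restriction of ${\rm Hess}_M\,r$. Writing the metric of $U$ as ${\rm d}r^2+g_r$, we obtain $\partial_rg_r=2(c/s)g_r$. Thus $g_r=s(r)^2g_{\mathbb S^{n-1}}$, and $U$ is isometric to $B_\kappa(R)$.

Finally, the Gauss equation and minimality give
$$n(n-1)\kappa={\rm Scal}_U\le n(n-1)\kappa-|{\rm II}|^2,$$
where ${\rm II}$ is the second fundamental form. So $U$ is totally geodesic. \hfill $\square$\\

{\it Proof of Theorem \ref{thm-sphere}.} (i) The radius $R\le\pi/2$ exists because $\lambda_1(\Omega)\ge n$. Let $u>0$ be a first eigenfunction, and put
$$G(t)=\int_0^t\varphi(\min\{\rho,\pi-\rho\})\,{\rm d}\rho,\qquad0\le t\le\pi.$$
Since $G'(0)=G'(\pi)=0$, the function $o\mapsto\int_\Omega G(d(o,\cdot))u^2$ is of class $C^1$ on $\mathbb S^N$. Its gradient is again $-\int_\Omega\Phi u^2$. At a minimum point we therefore have \eqref{center} and \eqref{rayleigh}, and Proposition \ref{prop-key} gives $\lambda_2(\Omega)\le\Lambda$.

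In the case of equality, (a)--(c) and the claim following them hold with the same proofs. The component $U$ is mapped into one of the two disjoint open caps of radius $R$ about $o$ and $-o$. On $U$, the function $r$ is the distance from the center of that cap. The rest of the proof of Theorem \ref{thm-CH} (ii) applies with this center.

(ii) The spherical Faber-Krahn inequality \cite{Sperner} gives $\lambda_1(\Omega)\ge\lambda_1(\Omega^\star)\ge n$. So (i) applies, and $R$ does not exceed the radius of $\Omega^\star$. Ashbaugh and Benguria \cite{AB01} proved that the ratio $\lambda_2/\lambda_1$ of a cap is an increasing function of its radius on $(0,\pi/2]$. Hence
$$\frac{\lambda_2(\Omega)}{\lambda_1(\Omega)}\le\frac{\lambda_2(B_1(R))}{\lambda_1(B_1(R))}\le\frac{\lambda_2(\Omega^\star)}{\lambda_1(\Omega^\star)}.$$
The equality case follows from (i). \hfill $\square$

\section{Sharp inequalities on general submanifolds and symmetric spaces}\label{sect-4}

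When $H\ne0$, the term $yE$ in \eqref{key} may be negative. The next estimate controls it by means of the term $(1-\tau)D$.

\begin{proposition}\label{prop-cn}
For $\kappa=0$, the number
$${\sf c}_n=\sup_{0<r<R}\frac{y^2}{4\psi D}$$
is finite and depends only on $n$.
\end{proposition}

{\it Proof.} Under dilations $y$ scales like $R^{-1}$ and $D$ like $R^{-2}$, so ${\sf c}_n$ does not depend on $R$. By Proposition \ref{prop-ode}, the quotient is continuous on $(0,R)$, and only the endpoints need attention.

Near $0$ we have $y=O(r)$ and $\psi\to1$. Since $\mu$ is comparable to $r^{n+1}$, integration of \eqref{mu} bounds $\delta$ below by a positive multiple of $r$. By \eqref{D-split}, $D\ge n\varphi^2\delta/r$, which is bounded below by a positive multiple of $r^2$.

Near $R$ we have $y=O(R-r)$ and $\psi\sim|\varphi''(R)|(R-r)^2$, while $D\to\gamma-n/R^2>0$. So the quotient is bounded at both ends. \hfill $\square$\\

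{\it Proof of Theorem \ref{thm-H}.} Take $\kappa=0$, and choose $R$ so that
$$\lambda=\lambda_1(\Omega)+{\sf c}_nH_0^2.$$
This number is positive: if $H_0=0$ we can use \eqref{mckean}, whose proof needs $H=0$ only on $\Omega$. Let $u$ be a first eigenfunction, and choose $o$ as in the proof of Theorem \ref{thm-CH}, so that \eqref{center} holds. By \eqref{traced}, on $\Omega\cap\{0<r<R\}$ we have
$$(1-\tau)D+yE\ge(1-\tau)D-yH_0\sqrt{1-\tau}\ge-\frac{y^2H_0^2}{4D}\ge-{\sf c}_nH_0^2\psi.$$
Proposition \ref{prop-key} gives $\mathcal Q(u)\ge-{\sf c}_nH_0^2\int_\Omega\psi u^2$. Since $1-\psi=\varphi^2$, it follows that
\begin{align*}
\lambda_2(\Omega)\int_\Omega\varphi^2u^2\le\int_\Omega|\nabla(u\Phi)|^2&=\Lambda\int_\Omega\varphi^2u^2-{\sf c}_nH_0^2\int_\Omega u^2-\mathcal Q(u)\\
&\le\left(\Lambda-{\sf c}_nH_0^2\right)\int_\Omega\varphi^2u^2.
\end{align*}
As $\Lambda={\sf K}_n\lambda$, this is the asserted inequality. The constant ${\sf K}_n$ is optimal by Proposition \ref{prop-local}, because $H$ is locally bounded. \hfill $\square$\\

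{\it Proof of Theorem \ref{thm-ross}.} Let $n$ be the real dimension of the space $M=\Sigma$, and let $\nu\in\{2,4,8\}$ be that of the underlying division algebra. Normalize the sectional curvature to lie in $[-4,-1]$. The volume density in polar coordinates is
$$J=\sinh^{n-1}r\,\cosh^{\nu-1}r.$$
One has $\tau=1$, $\Delta r=J'/J$ and
$$|\nabla\theta|^2=\frac{n-\nu}{\sinh^2r}+\frac{\nu-1}{\sinh^2r\cosh^2r}=-\left(\frac{J'}J\right)'=:a.$$
For every $r>0$, the first non-zero eigenvalue of the geodesic sphere of radius $r$ is $a(r)$, and the components of $\theta$ are eigenfunctions for it; see \cite{AS,BLP}. Therefore the description of the first two eigenvalues given in Section \ref{sect-2} applies to $B$, with the present $J$ and $a$. Let $R$ be the radius of $B$, and let $\lambda=\lambda_1(B)$, $\Lambda=\lambda_2(B)$.

Relations \eqref{riccati}, \eqref{identity} and \eqref{exact}, as well as Proposition \ref{prop-ode} (i), used only this description and the strict decrease of $a$. They remain valid, and \eqref{identity} now says that $W=0$. Thus
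$$\mathcal Q(f)=\int_{\{r<R\}}\psi|\nabla f+pf\nabla r|^2+\int_{\{r\ge R\}}(\gamma-a)f^2.$$
On $\{r\ge R\}$ we have $\gamma-a\ge\gamma-a(R)>0$, so $\mathcal Q\ge0$. Choosing $o$ so that \eqref{center} holds, we deduce $\lambda_2(\Omega)\le\Lambda$ from \eqref{rayleigh}.

If equality holds, then $\mathcal Q(u)=0$. Hence $\Omega\subset B(o,R)$, and $u$ is a positive multiple of $z(r)$ almost everywhere in this ball. As before, $B(o,R)\setminus\Omega$ has zero capacity. The converse is immediate. \hfill $\square$

\end{document}
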